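\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\vs}{\varsigma}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\gin}{\gamma_{\mathrm{in}}}
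\newcommand{\gout}{\gamma_{\mathrm{out}}}
\allowdisplaybreaks

\begin{document}

\title[Vlasov-Poisson-Landau system in a spherical shell]{Eventual Regularity of Large Solutions for the Vlasov-Poisson-Landau System with Coulomb Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-species Vlasov-Poisson-Landau system with Coulomb potential in a spherical shell with Maxwellian inflow. For every spherically symmetric initial datum of finite mass, energy and entropy, we construct a global renormalized solution that becomes bounded, rapidly decaying in velocity and classical after a finite time, and then converges exponentially to the Maxwellian. The data may be arbitrarily large, and no bound on the hydrodynamic quantities is assumed. The waiting time depends only on the relative entropy of the datum and tends to zero with it. The proof is a De Giorgi iteration in which the gain of integrability in space comes from conservation laws for the level sets of the solution.
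\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Equations}
The Vlasov-Poisson-Landau (VPL) system for ions $(+)$ and electrons $(-)$ in a domain $\Omega\subset\R^3$ reads
\begin{equation}\label{VPL}
\left\{\begin{aligned}
&\pa_tF_\pm+v\cdot\na_xF_\pm\pm E\cdot\na_vF_\pm=Q(F_++F_-,F_\pm),\\
&E=-\na_x\phi,\qquad-\Delta_x\phi=\int_{\R^3}(F_+-F_-)\,dv,\\
&F_\pm(0,x,v)=F_{0,\pm}(x,v).
\end{aligned}\right.
\end{equation}
The unknowns $F_\pm(t,x,v)$ are nonnegative. We take the Landau operator with Coulomb potential,
\[
Q(G,F)=\na_v\cdot\big(a[G]\na_vF-b[G]F\big)=a[G]:\na_v^2F+8\pi GF,
\]
where, with convolutions in $v$,
\[
a[G]=\Phi*G,\qquad b[G]=(\na\cdot\Phi)*G,\qquad\Phi(z)=\frac{|z|^2I-z\otimes z}{|z|^3}.
\]
This is the case $\gamma=-3$ in the usual scale of potentials.

\subsection{Spatial domain and boundary condition}
The plasma lies between two concentric spheres:
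\[
\Omega=\{x\in\R^3:R_1<|x|<R_2\},\qquad0<R_1<R_2<\infty.
\]
Let $\nn$ be the outward normal. Let $\gin$ and $\gout$ be the parts of $\pa\Omega\times\R^3$ where $v\cdot\nn<0$ and $v\cdot\nn>0$. The walls are grounded and emit a Maxwellian:
\begin{equation}\label{BC}
F_\pm=\mu:=(2\pi)^{-3/2}e^{-|v|^2/2}\ \text{ on }\gin,\qquad\phi=0\ \text{ on }\pa\Omega.
\end{equation}
A function is called \emph{symmetric} if it is invariant under $(x,v)\mapsto(Ox,Ov)$ for all $O\in O(3)$. It need not be isotropic in $v$.

\medskip
How little must one assume on the data of \eqref{VPL} to obtain a regular solution that relaxes to equilibrium? Guo \cite{Guo} treated small smooth perturbations of $\mu$ on the torus, and Dong-Guo-Ouyang \cite{DGO} treated small perturbations in a domain with specular reflection. Duan-Liu-Sakamoto-Strain \cite{DLSS} lowered the regularity for the Landau and Boltzmann equations to the Wiener space $L^1_kL^2_v$. Deng-Duan \cite{DD}, the starting point of this paper, obtained the corresponding result for the VPL system with $\gamma\ge-2$. For the Landau equation without field, see also Chen-Nguyen-Yang \cite{CNY} on critical spaces, and Carrapatoso-Mischler \cite{CM} and Ouyang-Wu \cite{OW} on bounded domains. These global results need data that are small in a norm which the physical a priori bounds do not control.

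Under the physical bounds alone, the theory of Lions \cite{Lions}, Villani \cite{Vil} and Alexandre-Villani \cite{AV} gives renormalized solutions with a defect measure; see \cite{Mis,JZ} for boundary problems for related equations. The regularity theory for large inhomogeneous solutions is conditional on pointwise bounds, either for hydrodynamic quantities or for the solution itself \cite{GIMV,HS,GHS}. Guillen-Silvestre \cite{GS} proved global regularity in the homogeneous case. Golding-Henderson \cite{GH} proved it for the inhomogeneous Landau-Fermi-Dirac equation, where the exclusion principle supplies an $L^\infty$ bound. For $\gamma\in(\sqrt3,2]$, singularities do form \cite{Bed}. In one space dimension, Bony's functional \cite{Bony} has led to large-data results for the cutoff Boltzmann equation under restrictions on the kernel at small relative velocities \cite{Cer,BCP,Wyn}. That is the region where the Coulomb kernel is singular.

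We prove that, in the symmetric class, the physical bounds suffice for regularity after a finite time. This is a kinetic counterpart of Leray's eventual regularity theorem for the Navier-Stokes equations \cite{Leray}. We know of no published unconditional regularity theorem for arbitrary finite-entropy data for the inhomogeneous Landau-Coulomb equation, with or without field or symmetry.

\subsection{Notations}
We write $\jv=(1+|v|^2)^{1/2}$, $B_N=\{|v|\le N\}$, $s\wedge s'=\min\{s,s'\}$, $G_*=G(v_*)$, and
\[
\omega=\jv^{-6},\qquad S=F_++F_-,\qquad\varrho=\int_{\R^3}S\,dv,\qquad\cT_\pm=\pa_t+v\cdot\na_x\pm E\cdot\na_v.
\]
The indices $i,i'$ run over $\{+,-\}$, and $\na$ means $\na_v$. We put $r=|x|$ and $v_r=v\cdot x/|x|$. The total variation of a measure is $\|\cdot\|_\cM$. Constants may depend on $\Omega$ without mention.

\subsection{Function space}
The only quantity we require to be finite is the relative entropy
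\[
\cH(F)=\sum_i\int_{\Omega\times\R^3}\hh(F_i)\,dxdv+\frac12\int_\Omega|E|^2dx,\qquad\hh(s)=s\log\frac s\mu-s+\mu.
\]
For symmetric $F$ we have $E=E_r(r)x/r$, with $\pa_r(r^2E_r)=r^2\int(F_+-F_-)dv$ and $\int_{R_1}^{R_2}E_r\,dr=0$. Hence
\begin{equation}\label{Ebound}
\|E\|_{L^\infty}\le C\|F_+-F_-\|_{L^1_{x,v}}.
\end{equation}
So $\cH(F)<\infty$ exactly when $F$ has finite mass, energy and entropy. We will use the elementary bounds
\begin{equation}\label{Hbound}
\int F_i(1+|v|^2+\log_+F_i)\,dxdv\le C(1+\cH(F)),\qquad(\sqrt s-\sqrt\mu)^2\le\hh(s)\le\frac{(s-\mu)^2}\mu.
\end{equation}
In particular $\|F-\mu\|_{L^1}\le C(\cH(F)+\cH(F)^{1/2})$.

\begin{Def}\label{DefRen}
A symmetric pair $F=(F_+,F_-)\ge0$, with $E$ determined by \eqref{VPL} and \eqref{BC}, is a \emph{global renormalized solution with defect measure} if the following hold.

\noindent(1) $\cH(F(t))\le\cH(F_0)$ for a.e. $t>0$, and $\pa_t\int F_i\,dv+\na_x\cdot\int vF_i\,dv=0$ in $\Omega$, with initial value $\int F_{0,i}\,dv$.

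\noindent(2) Let $\beta\in C^2([0,\infty))$ be concave and constant near infinity, and let $\tilde\beta'=\sqrt{-\beta''}$. Then $\tilde\beta(F_i)\in H^1_{loc}(\R^3_v)$ for a.e. $(t,x)$, and
\begin{multline}\label{ren}
\cT_i\beta(F_i)\ge\na^2:\big(a[S]\beta(F_i)\big)-2\na\cdot\big(b[S]\beta(F_i)\big)\\
+8\pi S\big(F_i\beta'(F_i)-\beta(F_i)\big)+a[S]\na\tilde\beta(F_i)\cdot\na\tilde\beta(F_i).
\end{multline}
The inequality is tested against nonnegative functions in $C_c^\infty([0,\infty)\times\overline\Omega\times\R^3)$ that vanish on $\gout$, with initial value $\beta(F_{0,i})$ and incoming value $\beta(\mu)$.
\end{Def}

The defect measure is the difference between the two sides of \eqref{ren}.

\subsection{Main results}

\begin{Thm}[Existence, eventual regularity and large-time behavior]\label{Main}
For every $H>0$ there are $T,\delta>0$ with the following property. Let $F_0\ge0$ be symmetric with $\cH(F_0)\le H$. Then \eqref{VPL}, \eqref{BC} has a global renormalized solution with defect measure such that:

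\smallskip\noindent(1) For every $p\ge0$ there is $C_p=C_p(H)$ with
\begin{equation}\label{decay}
\|\jv^p(F(t)-\mu)\|_{L^\infty_{x,v}}+\|E(t)\|_{L^\infty_x}\le C_pe^{-\delta t},\qquad t\ge T.
\end{equation}

\smallskip\noindent(2) For $t>T$ the defect measure vanishes and the incoming trace of $F_\pm$ is $\mu$. The functions $F$, $\na_vF$, $\na_v^2F$ and $(\pa_t+v\cdot\na_x)F$ are locally H\"older continuous in $(T,\infty)\times\Omega\times\R^3$, and the equations hold pointwise there.
\end{Thm}

\begin{Thm}[Data of small entropy]\label{Small}
There is $\alpha>0$ such that for every $\tau\in(0,1]$ there are $h,C>0$ with the following property. If $F_0\ge0$ is symmetric and $\cH(F_0)\le h$, then Theorem \ref{Main} holds with $T=\tau$ and constants depending on $\tau$, and
\[
\sup_{t\ge\tau}\|\jv^6(F(t)-\mu)\|_{L^\infty_{x,v}}\le C\,\cH(F_0)^{\alpha/2}.
\]
\end{Thm}

If $F_0=\mu+\mu^{1/2}f_0$, then $\cH(F_0)\le C\|f_0\|^2_{L^2_{x,v}}$. So Theorem \ref{Small} covers symmetric perturbations that are small only in $L^2_{x,v}$. In both theorems the data may be unbounded, may contain vacuum, and need have no moment beyond the second.

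The results have limits. We do not prove regularity or uniqueness before time $T$, and for large data $T$ is not explicit. The symmetry, the condition $R_1>0$ and the inflow condition are all used in an essential way. On the other hand, the estimates also apply directly to bounded, rapidly decaying solutions of \eqref{VPL}. By Theorem \ref{ThmUnif} and Lemma \ref{LemMom}, their weighted $L^\infty$ norms cannot blow up after time $T$.

\smallskip
We now describe the proof. We run a De Giorgi iteration on the excess $g=\sum_i(F_i-\mu-\kappa\omega)_+$ and the deficit $d=\sum_i(\mu-\kappa\omega-F_i)_+$. Polynomially weighted levels were used by Alonso-Morimoto-Sun-Yang \cite{AMSY}. The usual hypoelliptic gain is not available, since $a[S]$ is bounded neither above nor below. Four observations replace it.

First, the uncontrolled term $Q(g,g)$ conserves mass, momentum and energy, and has a good sign against a truncated entropy, up to linear errors. All other terms are linear in the size of the level sets. A truncated entropy was used for the homogeneous equation by Golse-Gualdani-Imbert-Vasseur \cite{GGIV}.

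Second, Bony's functional applies to the level sets. Together with the entropy dissipation it gives a superlinear gain of integrability wherever the bounded part of $F$ has positive mass. This is a one-dimensional instance of Serre's compensated integrability \cite{Serre}.

Third, the excess could hide in regions where the bounded part of $F$ is missing. There the deficit carries a definite flux of radial momentum. A second interaction functional, between that momentum and the truncated entropy, shows that these regions contribute only a superlinear amount; see \eqref{shadow}.

Fourth, the Coulomb diffusion degenerates at large velocities, and no higher moments are known. The multiplier $x\cdot v$, as in the moment lemmas of Lions-Perthame \cite{LP}, bounds the energy of one level by the geometric mean of the mass and the energy of the previous level. This closes the iteration at the energy level.

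Section \ref{Sec2} introduces a regularized system and some tools. Section \ref{Sec3} contains the macroscopic estimates for the level sets, and Section \ref{Sec4} the iteration. Section \ref{Sec5} shows that large solutions reach the regime where the iteration applies. The main theorems are proved in Section \ref{Sec6}. The regularized system is solved in Section \ref{Sec7}.

\section{Preliminary}\label{Sec2}

For $0\le\ve\le1$ put $\Phi_\ve(z)=(|z|^2I-z\otimes z)(\ve^2+|z|^2)^{-3/2}$. Then
\[
\na\cdot\Phi_\ve=-2z(\ve^2+|z|^2)^{-3/2},\qquad k_\ve:=-\na^2:\Phi_\ve=6\ve^2(\ve^2+|z|^2)^{-5/2}.
\]
The kernel $k_\ve$ has mass $8\pi$, and $k_0$ is understood as $8\pi\delta_0$. Define $a_\ve,b_\ve,Q_\ve$ with $\Phi_\ve$ in place of $\Phi$, and let $c_\ve[G]=k_\ve*G$. We have $Q_\ve(G,F)=a_\ve[G]:\na^2F+c_\ve[G]F$ and
\begin{equation}\label{weakQ}
\int\psi\,Q_\ve(G,F)\,dv=\int\big(a_\ve[G]:\na^2\psi+2b_\ve[G]\cdot\na\psi\big)F\,dv.
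\end{equation}
This vanishes if $G=F$ and $\psi\in\{1,v,|v|^2\}$.

The regularized system consists of the Poisson equation, the conditions \eqref{BC}, and
\begin{equation}\label{reg}
\cT_iF_i=\cL F_i,\qquad\cL G:=\vt Q_\ve(S,G)+\vs\,\na\cdot(\na G+vG),\qquad\vt=\frac1{1+\ve\varrho},\quad\vs=1-\vt+\ve.
\end{equation}
For $\ve=0$ this is \eqref{VPL}. The term with $\vs$ only makes up for the diffusion removed by the factor $\vt$. All uniform estimates use just $0\le\vt\le1$, $0\le\vs\le2$ and $\vt+\vs\ge1$. We write
\[
\cL G=\na\cdot(A\na G-VG),\quad A=\vt a_\ve[S]+\vs I,\quad V=\vt b_\ve[S]-\vs v,\quad\Lambda:=-\na\cdot V=\vt c_\ve[S]+3\vs,
\]
and $J_i=A\na F_i-VF_i$.

A \emph{regular solution} on $[0,T_*]$ is a symmetric nonnegative weak solution $F\in C([0,T_*];L^2_{x,v})$ of the regularized system, with $\jv^pF\in L^\infty_{t,x,v}$ and $\jv^p\na F\in L^2_{t,x,v}$ for all $p$. These norms never enter the uniform estimates.

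We use the following trace theorem and chain rule \cite[Theorem 2.8]{CM}, \cite[Lemma 2.5]{Zhu}, \cite{Mis}. Let $u$ be a bounded weak solution of $\cT_iu=\cL u+\cR$ with $\na u,\cR\in L^2$, locally in $v$. Then $u$ is continuous in time with values in $L^2_{loc}$ and has a bounded trace. For $\beta\in C^{1,1}$,
\begin{equation}\label{chain}
\cT_i\beta(u)=\cL\beta(u)+\Lambda\big(u\beta'(u)-\beta(u)\big)+\beta'(u)\cR-\beta''(u)A\na u\cdot\na u,
\end{equation}
and Green's formula holds up to the boundary. The choice $\beta(u)=u_+^2$ gives the comparison principle. Approximating by sums of products, we also get, for smooth $\Gamma(t,x,v,s)$ with compact support in $v$,
\begin{equation}\label{green}
\Big[\int\Gamma(F_i)\,dxdv\Big]_0^{T_*}+\int_0^{T_*}\!\!\int_{\pa\Omega\times\R^3}\Gamma(F_i)\,v\cdot\nn=\int(\cT_i\Gamma)(F_i)-\int J_i\cdot\na\big[\pa_s\Gamma(F_i)\big].
\end{equation}
Here $\cT_i\Gamma$ is computed with $s$ fixed.

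Put $\xi_i=\1_{F_i>0}\na F_i/F_i$ and
\[
\cD(t,x)=\frac\vt2\sum_{i,i'}\iint F_iF_{i'*}(\xi_i-\xi_{i'*})\cdot\Phi_\ve(v-v_*)(\xi_i-\xi_{i'*})\,dvdv_*+\vs\sum_i\int F_i|\xi_i+v|^2dv.
\]

\begin{Lem}\label{LemH}
A regular solution satisfies, for $t_1<t_2$,
\begin{equation}\label{Hthm}
\cH(F(t_1))-\cH(F(t_2))=\int_{t_1}^{t_2}\!\!\int_\Omega\cD+\sum_i\int_{t_1}^{t_2}\!\!\int_{\gout}\hh(F_i)\,v\cdot\nn.
\end{equation}
Moreover, for every vector field $X(v)$, every $M>0$ and a.e. $(t,x)$,
\begin{gather}
\Big|\int J_i\cdot X\,dv\Big|^2\le C\,\cD\int F_i\,AX\cdot X\,dv,\label{flux}\\
\big\|(v-v_*)\times(\na_v-\na_{v_*})(F_iF_{i*})\big\|_{L^1(B_M\times B_M)}\le C_M\,\varrho\,(\cD/\vt)^{1/2}.\label{rot}
\end{gather}
\end{Lem}

\begin{proof}
Use \eqref{chain} with $\beta(s)=(s+\delta)\log(s+\delta)-\delta\log\delta$ and let $\delta\to0$. The quadratic term converges monotonically. Add the mass and energy balances. The collision terms give $-\sum_i\int(\xi_i+v)\cdot J_i\,dv=-\cD$, because
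\[
J_i=\vt\sum_{i'}\int F_iF_{i'*}\Phi_\ve(v-v_*)(\xi_i-\xi_{i'*})\,dv_*+\vs F_i(\xi_i+v).
\]
The work $\int E\cdot v(F_+-F_-)\,dxdv$ equals $-\frac12\frac d{dt}\|E\|_{L^2}^2$, by the continuity equation and $\phi|_{\pa\Omega}=0$. This proves \eqref{Hthm}. The other two bounds follow from the Cauchy-Schwarz inequality and $X\cdot\Phi_\ve(z)X=|z\times X|^2(\ve^2+|z|^2)^{-3/2}$.
\end{proof}

Thus, if $\cH(F(0))\le H$, the mass, the energy, the entropy and $\|E\|_{L^\infty}$ stay bounded by $C(H)$.

\begin{Lem}\label{LemEll}
Let $G\ge0$ and $R\ge1$. Suppose that, for every straight line, the points of $B_R$ at distance at least $l$ from the line carry $G$-mass at least $\lambda$. Then $a_\ve[G](v)\ge c\lambda l^2R^{-3}\jv^{-3}I$ for all $\ve\in[0,1]$.
\end{Lem}

\begin{proof}
If $|X|=1$, then $|(v-v_*)\times X|$ is the distance from $v_*$ to the line $v+\R X$. Also $\ve^2+|v-v_*|^2\le CR^2\jv^2$ for $v_*\in B_R$.
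\end{proof}

The next lemma is the one-dimensional div-curl estimate behind Bony's functional.

\begin{Lem}\label{LemDC}
Let $u_1,u_2,j_1,j_2$ be bounded functions of $(t,r)\in\R^2$ with compact support, such that $s_k=\pa_tu_k+\pa_rj_k$ are finite measures. Then
\[
\Big|\int(u_1j_2-u_2j_1)\,dtdr\Big|\le\|s_1\|_\cM\|u_2\|_{L^\infty_tL^1_r}+\|s_2\|_\cM\|u_1\|_{L^\infty_tL^1_r}.
\]
\end{Lem}

\begin{proof}
By mollification we may assume that all functions are smooth. Put $P=\int_{-\infty}^ru_1$, so that $\pa_tP=-j_1+\int_{-\infty}^rs_1$. Then
\[
0=\int\pa_t(Pu_2)\,dtdr=\int\Big(u_1j_2-u_2j_1+Ps_2+u_2\int_{-\infty}^rs_1\Big)dtdr.\qedhere
\]
\end{proof}

For compactness only, we use the averaging lemma of \cite{DLM} in the following form. Let $1<p\le2$, $s<1$ and $k\ge0$. Suppose that, locally, $f^n$ is bounded in $L^p$ and $(\pa_t+v\cdot\na_x)f^n$ is bounded in $W^{-s,p}_{t,x}W^{-k,p}_v$. Then $\int f^n\psi\,dv$ is relatively compact in $L^p_{loc}$ for every $\psi\in C_c^\infty(\R^3)$.

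\begin{Lem}\label{LemComp}
Let $F^n$ be regular solutions on $[0,T_*]$ with parameters $\ve_n\to0$ and $\cH(F^n(0))\le H$. Then
\begin{equation}\label{locgrad}
\int\1_{|v|\le M}\1_{F^n_i\le M}\,A^n\na F^n_i\cdot\na F^n_i\,dtdxdv\le C(H,T_*,M).
\end{equation}
A subsequence converges in $L^1_{t,x,v}$ to some $F$. Along it, $E^n\to E$ in $L^1_tL^\infty_x$. Also $A^n\to a[S]$, $\na\cdot A^n\to b[S]$, $V^n\to b[S]$ and $\Lambda^n\to8\pi S$ in $L^1((0,T_*)\times\Omega\times B_M)$ for every $M$.
\end{Lem}

\begin{proof}
The mass bound shows that $A^n,\na\cdot A^n,V^n,\Lambda^n$ are bounded in $L^1((0,T_*)\times\Omega\times B_M)$. In \eqref{chain} take $u=F_i^n$ and a concave $\beta$ that is constant near infinity and has $\beta''=-1$ on $[0,M]$. Test against a cutoff in $v$. Every term other than the last is bounded, and \eqref{locgrad} follows.

Now let $\beta$ be any smooth function that is constant near infinity. By \eqref{chain} and \eqref{locgrad}, $(\pa_t+v\cdot\na_x)\beta(F^n_i)$ is a sum of $v$-derivatives of functions bounded in $L^1_{loc}$. The averaging lemma applies with $p$ close to $1$. By \eqref{Hbound}, the sequence $F^n$ is equi-integrable and tight. Hence its mollifications in $v$ are relatively compact in $L^1_{t,x,v}$.

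It remains to control translations in $v$. Let $Z_n$ be the set of $(t,x)$ where $\varrho^n\ge\delta$ and $\int S^n(|v|^2+\log_+S^n)dv\le1/\delta$. On $Z_n\times B_M$, Lemma \ref{LemEll} gives $A^n\ge c(\delta,M)I$. So $\na(F^n_i\wedge M)$ is bounded in $L^2(Z_n\times B_M)$. The complement of $Z_n$ is the union of a set where $\varrho^n<\delta$ and a set of measure $O(\delta)$. Its $F^n$-mass therefore tends to zero with $\delta$, uniformly in $n$. It follows that $\|F^n(\cdot,\cdot,\cdot+y)-F^n\|_{L^1}\to0$ as $y\to0$, uniformly in $n$. This proves compactness in $L^1$. Along a further subsequence $\vt^n\to1$ and $\vs^n\to0$ a.e., and the other assertions follow from \eqref{Ebound} and the form of the kernels.
\end{proof}

\section{Macroscopic estimates for the level sets}\label{Sec3}

In this section we fix $H>0$, $\tau\in(0,1]$, $\kappa\in(0,10^{-2}]$ and $\ve\in[0,1]$. We fix a regular solution on $[0,2\tau]$ with $\cH(F(0))\le H$. Note that $\mu-\kappa\omega\ge\mu/2$ on $B_1$. Here and in Section \ref{Sec4}, $X\lesssim X'$ means $X\le C\kappa^{-C'}X'$, where $C=C(H,\tau)$ and $C'$ is absolute.

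For $n\ge0$ put
\[
\kappa_n=\kappa(1-2^{-n-1}),\qquad t_n=\tau(1-2^{-n}),\qquad U_n=(t_n,2\tau)\times\Omega,
\]
and
\[
g_i^n=(F_i-\mu-\kappa_n\omega)_+,\qquad d_i^n=(\mu-\kappa_n\omega-F_i)_+.
\]
We denote these four functions also by $w^n_j$, $1\le j\le4$. They are extended by zero to $x\notin\Omega$ and to $t>2\tau$. Let
\[
g^n=g^n_++g^n_-,\quad d^n=d^n_++d^n_-,\quad w^n=g^n+d^n,\quad\eta^n=\sum_j(1+w^n_j)\log(1+w^n_j)\ge w^n.
\]
The quantities to be iterated are
\[
m_n=\int_{U_n\times\R^3}w^n,\qquad M_n=\int_{U_n\times\R^3}\eta^n,\qquad Y_n=\int_{U_n\times\R^3}\big(\eta^n+|v|^2w^n\big).
\]
They are nonincreasing in $n$, and $m_n\le M_n\le Y_n\le C(H)$. For $n\ge1$,
\begin{equation}\label{gap}
w_j^{n-1}\ge2^{-n-1}\kappa\,\omega\quad\text{on }\{w_j^n>0\}.
\end{equation}
Let $\chi_n(t)$ be smooth and nondecreasing, equal to $0$ near $(-\infty,t_{n-1}]$ and to $1$ on $[t_n,\infty)$, with $\chi_n'\lesssim2^n$.

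We now fix $n\ge1$ and drop the index $n$ from $g,d,w,\eta,\chi$. We split
\[
S=S^\flat+g,\qquad S^\flat=\sum_iF_i\wedge(\mu+\kappa_n\omega)\le C\omega.
\]
Then $a_\ve[S^\flat]$, $b_\ve[S^\flat]$ and $c_\ve[S^\flat]$ are bounded by an absolute constant. Each $w_j$ is the positive part of a function $u_j=\sigma(F_i-\mu)-\kappa_n\omega$ with $\sigma=\pm1$. This function solves
\[
\cT_iu_j=\cL u_j+\cR_j,\qquad\cR_j=(\cL-\cT_i)(\sigma\mu+\kappa_n\omega).
\]
The non-divergence form of $Q_\ve$ and the bound on $E$ give
\begin{equation}\label{Rbound}
|\cR_j|\lesssim\omega\,(1+K*g),\qquad K=|z|^{-1}+k_\ve,\qquad\text{and}\qquad K*(\jv^2\omega)\le C.
\end{equation}

\begin{Lem}\label{LemCons}
For $q=g$ and for $q=d$,
\begin{gather}
\Big\|\pa_t\int\chi q\,dv+\na_x\cdot\int v\chi q\,dv\Big\|_\cM+\|\chi q\|_{L^\infty_tL^1_{x,v}}\lesssim2^nm_{n-1},\label{mass}\\
\Big\|\pa_t\int v\chi q\,dv+\na_x\cdot\int v\otimes v\,\chi q\,dv\Big\|_\cM+\|v\chi q\|_{L^\infty_tL^1_{x,v}}\lesssim2^n(m_{n-1}Y_{n-1})^{1/2},\label{mom}\\
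\int\chi|v|^2q\,dtdxdv\lesssim2^n(m_{n-1}Y_{n-1})^{1/2}.\label{virial}
\end{gather}
The measures are taken on all of $\R_t\times\R^3_x$.
\end{Lem}

\begin{proof}
In \eqref{chain} take $\beta$ vanishing on $(-\infty,0]$ with $\beta''=\delta^{-1}\1_{(0,\delta)}$, and let $\delta\to0$. Since $u_j<0$ on $\gin$, we obtain
\begin{equation}\label{kato}
\cT_iw_j=\cL w_j+\1_{w_j>0}\cR_j-\nu_j\qquad\text{in }(0,\infty)\times\R^3\times\R^3.
\end{equation}
The measure $\nu_j\ge0$ collects the limit of the quadratic term, the outgoing flux, and the trace at $t=2\tau$. All other terms decay rapidly in $v$. So $\chi\nu_j$ has finite moments, and \eqref{kato} may be tested against polynomials in $v$.

Let $\psi$ be $1$, a component of $v$, or $|v|^2$, and let $k$ be its degree. Sum \eqref{kato} over the two species in $q$, and call the resulting measure $\nu$. Then
\begin{equation}\label{balance}
\pa_t\int\psi\chi q\,dv+\na_x\cdot\int v\psi\chi q\,dv=s_\psi-\int_v\psi\chi\,d\nu.
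\end{equation}
We claim that
\begin{equation}\label{source}
\|s_\psi\|_{L^1}\lesssim2^n\int_{U_{n-1}\times\R^3}\jv^kw^{n-1}.
\end{equation}
The terms coming from $\chi'$, from $E$, from $\vs$ and from $Q_\ve(S^\flat,q)$ satisfy this bound by integration by parts and \eqref{weakQ}. So do the terms $\1_{w_j>0}\cR_j$, by \eqref{gap} and \eqref{Rbound}. There remains $\vt\int\psi Q_\ve(g,q)\,dv$. If $q=g$, it vanishes. If $q=d$, it is at most $C\int g\,dv$ by \eqref{weakQ}, because $d\le2\mu$ and $|z|^{-2}$ is locally integrable. This proves \eqref{source}.

Integrate \eqref{balance} for $\psi=1$ and $\psi=|v|^2$. Since $\nu\ge0$,
\[
\|\chi q\|_{L^\infty_tL^1_{x,v}}+\int\chi\,d\nu\lesssim2^nm_{n-1},\qquad\||v|^2\chi q\|_{L^\infty_tL^1_{x,v}}+\int|v|^2\chi\,d\nu\lesssim2^nY_{n-1}.
\]
This gives \eqref{mass}, and the Cauchy-Schwarz inequality gives \eqref{mom}. Finally, test the measure in \eqref{mom} against the vector field $x$, which is bounded on its support. The result is \eqref{virial}.
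\end{proof}

The bounded part of the solution produces the dissipation
\[
\cI_n(t,x)=\sum_j\int\frac{A^\flat\na w_j\cdot\na w_j}{1+w_j}\,dv,\qquad A^\flat=\vt a_\ve[S^\flat]+\vs I.
\]

\begin{Lem}\label{LemEnt}
We have
\[
\Big\|\pa_t\int\chi\eta\,dv+\na_x\cdot\int v\chi\eta\,dv\Big\|_\cM+\|\chi\eta\|_{L^\infty_tL^1_{x,v}}+\int_{U_n}\cI_n\lesssim2^nY_{n-1}.
\]
\end{Lem}

\begin{proof}
Use \eqref{chain} with $\beta(u)=(1+u_+)\log(1+u_+)-u_+$. Then $\sum_j\beta(u_j)=\eta-w$ and
\[
u_j\beta'(u_j)-\beta(u_j)=\tilde w_j:=w_j-\log(1+w_j)\in[0,w_j].
\]
The boundary terms have the good sign, as in \eqref{kato}. Integrating in $v$, we get
\begin{multline}\label{ent1}
\pa_t\int(\eta-w)\,dv+\na_x\cdot\int v(\eta-w)\,dv+\cI_n+\vt\sum_i\int\frac{a_\ve[g]\na g_i\cdot\na g_i}{1+g_i}\,dv\\
\le\sum_j\int\big(\Lambda\tilde w_j+|\cR_j|\log(1+w_j)\big)\,dv.
\end{multline}
Let $\tilde g=\sum_i\big(g_i-\log(1+g_i)\big)$. Since $\Lambda\le C+\vt c_\ve[g]$ and $d\le2\mu$,
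\[
\sum_j\int\Lambda\tilde w_j\,dv\le C\int w\,dv+\vt\int\tilde g\,c_\ve[\tilde g]\,dv+\sum_i\int g\,c_\ve[\log(1+g_i)]\,dv.
\]
The middle term is quadratic, and it is absorbed by the left side of \eqref{ent1}. Indeed, $\na\tilde g=\sum_ig_iX_i$ with $X_i=\na\log(1+g_i)$. As $\Phi_\ve\ge0$,
\[
\int\tilde g\,c_\ve[\tilde g]\,dv=\sum_{i,i'}\iint g_ig_{i'*}\,X_i\cdot\Phi_\ve(v-v_*)X_{i'*}\le\sum_i\int g_i\,a_\ve[g]X_i\cdot X_i\le\sum_i\int\frac{a_\ve[g]\na g_i\cdot\na g_i}{1+g_i}.
\]
For the other terms we use $y\log(1+y')\le y\log(1+y)+y'$, valid for $y,y'\ge0$. It gives
\[
\int g\,c_\ve[\log(1+g_i)]\,dv\le8\pi\int\big(g\log(1+g)+g\big)dv\le C\int\eta\,dv.
\]
With $y=g_*/\omega_*$ it also gives $g_*\log(1+w_j)\le g_*\log(1+g_*/\omega_*)+\omega_*w_j$. By \eqref{Rbound},
\[
\int|\cR_j|\log(1+w_j)\,dv\lesssim\int\big(w+g\log(1+g/\omega)\big)dv\lesssim\int(\eta+|v|^2w)\,dv.
\]
Hence the compactly supported distribution $s=\pa_t\int\chi(\eta-w)dv+\na_x\cdot\int v\chi(\eta-w)dv$ satisfies $s+\chi\cI_n\le f$ for some $f\ge0$ with $\|f\|_{L^1}\lesssim2^nY_{n-1}$. So $s$ is a measure. Its integral is zero, and therefore $\|s\|_\cM\le2\|f\|_{L^1}$ and $\int\chi\cI_n\le\|f\|_{L^1}$. Add \eqref{mass}, and integrate in time to obtain the $L^\infty_tL^1_{x,v}$ bound.
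\end{proof}

We measure the presence of the bounded part of $F$ by
\[
\lambda(t,x)=\sum_i\int F_i\wedge\big(\mu-\tfrac\kappa2\omega\big)_+dv\in[0,2].
\]
The integrand, summed over $i$, is at most $1\wedge S^\flat$. It is supported in a ball $B_R$ with $1\le R\lesssim1$. A tube of radius $l$ meets $B_R$ in a volume at most $2\pi Rl^2$. So Lemma \ref{LemEll} with $l^2=\lambda/(4\pi R)$, together with $\vt+\vs\ge1$, yields
\begin{equation}\label{ell}
A^\flat\gtrsim\lambda^2\jv^{-3}I.
\end{equation}
No lower bound for $\lambda$ is available. The second estimate below takes its place. This is the step that needs the symmetry. Put
\[
\cB_n(t,x)=\iint w\,w_*\,(v_r-v_{*r})^2\,dvdv_*.
\]

\begin{Thm}\label{ThmMacro}
For $n\ge1$,
\begin{gather}
\int_{U_n}\cB_n\lesssim4^nm_{n-1}Y_{n-1},\label{bony}\\
M_n\lesssim4^nm_{n-1}^{1/2}Y_{n-1}^{3/2}+\int_{U_{n-1}\times\R^3}\lambda\,\jv\,\eta^n.\label{shadow}
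\end{gather}
\end{Thm}

\begin{proof}
For a symmetric function $f$ write $[f](t,r)=r^2\chi\int f\,dv$, evaluated at $|x|=r$. Test the scalar measures in Lemmas \ref{LemCons} and \ref{LemEnt} against $\varphi(t,|x|)$. This gives
\[
\|\pa_t[q]+\pa_r[v_rq]\|_\cM\lesssim2^nm_{n-1},\qquad\|\pa_t[\eta]+\pa_r[v_r\eta]\|_\cM\lesssim2^nY_{n-1}.
\]
Test the measure in \eqref{mom} against $\varphi(t,|x|)x/|x|$. This produces the extra term $r^{-1}[(|v|^2-v_r^2)q]$, which \eqref{virial} controls because $r\ge R_1$. Thus
\[
\|\pa_t[v_rq]+\pa_r[v_r^2q]\|_\cM\lesssim2^n(m_{n-1}Y_{n-1})^{1/2}.
\]
These bounds hold for $q=g,d$, and so for $q=w$.

\medskip\noindent{\bf Step 1. Mass against momentum.}
Apply Lemma \ref{LemDC} to $([w],[v_rw])$ and $([v_rw],[v_r^2w])$. We have $[w][v_r^2w]-[v_rw]^2=\frac12r^4\chi^2\cB_n$ and $m_{n-1}\le Y_{n-1}$. This proves \eqref{bony}.

\medskip\noindent{\bf Step 2. Entropy against the momentum of the deficit.}
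Apply Lemma \ref{LemDC} to $([\eta],[v_r\eta])$ and $([v_rd],[v_r^2d])$:
\begin{equation}\label{sh1}
\int[\eta][v_r^2d]\,dtdr\lesssim4^nm_{n-1}^{1/2}Y_{n-1}^{3/2}+\int\big|[v_r\eta][v_rd]\big|\,dtdr.
\end{equation}
Let $\ell=(\mu-\kappa_n\omega)_+$. Then $d=2\ell-\sum_iF_i\wedge\ell$. The function $\ell$ is even in $v$, is supported in $B_R$, and is at least $\mu/2$ on $B_1$. Also $\sum_i\int F_i\wedge\ell\,dv\le\lambda$. Hence, in $U_{n-1}$,
\[
\Big|\int v_rd\,dv\Big|\le R\lambda,\qquad\int v_r^2d\,dv\ge c-R^2\lambda,
\]
with an absolute $c>0$. Inserting these in \eqref{sh1} gives \eqref{shadow}.
\end{proof}

\section{Pointwise estimates}\label{Sec4}

\begin{Thm}\label{ThmEps}
There is an absolute $\alpha>0$ such that for all $H>0$ and $\tau\in(0,1]$ there are $\delta_0,C>0$ with the following property. Let $\ve\in[0,1]$, and let $F$ be a regular solution on $[0,2\tau]$ with
\[
\cH(F(0))\le H,\qquad\mathfrak m:=\int_0^{2\tau}\|F(t)-\mu\|_{L^1_{x,v}}dt\le\delta_0.
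\]
Then $|F_\pm-\mu|\le C\mathfrak m^\alpha\omega$ for $\tau\le t\le2\tau$.
\end{Thm}

\begin{proof}
We keep the notation of Section \ref{Sec3}. We have $m_n\le\mathfrak m$, and we may assume $0<m_n\le1$ for all $n$.

\medskip\noindent{\bf Step 1. Measure of the level sets.}
Fix $j$, $s>0$, $N\ge1$ and $(t,x)\in U_{n+1}$. Let $W=\{v\in B_N:w_j^{n+1}>s\}$. A slab of half-width $|W|/(4\pi N^2)$ contains at most half of $W$. Therefore
\[
\cB_{n+1}\ge s^2\iint_{W\times W}(v_r-v_{*r})^2\,dvdv_*\ge cs^2N^{-4}|W|^4.
\]
Next let $y=(1+w_j^{n+1})^{1/2}-1$. Then $y^2\le w_j^{n+1}$, and $y^2\ge c(s\wedge s^2)$ on $W$. The embedding $H^1(B_N)\subset L^6(B_N)$ is uniform in $N\ge1$. With \eqref{ell} it gives
\[
\lambda^2(s\wedge s^2)|W|^{1/3}\lesssim N^3\Big(\cI_{n+1}+\int w^{n+1}dv\Big).
\]
Since $\lambda\le2$, we have $\lambda^2|W|\le C(|W|^4)^{2/11}(\lambda^2|W|^{1/3})^{9/11}$. By H\"older's inequality, \eqref{bony} and Lemma \ref{LemEnt},
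\begin{equation}\label{level}
\int_{U_{n+1}}\lambda^2\big|\{v\in B_N:w_j^{n+1}>s\}\big|\,dtdx\lesssim4^nN^4m_n^{2/11}Y_n\max\{s^{-13/11},s^{-2}\}.
\end{equation}

\medskip\noindent{\bf Step 2. Gain of integrability.}
We claim that
\begin{equation}\label{Z}
Z:=\sum_j\int_{U_{n+1}\times\R^3}\lambda^2w_j^{n+2}\log^2(e+w_j^{n+2})\lesssim16^nm_n^{2/99}Y_n.
\end{equation}
For $s\ge1$, use \eqref{level} on $B_N$ and Chebyshev's inequality outside $B_N$, with $N=(s/m_n)^{1/33}$:
\[
\int_{U_{n+1}\times\R^3}\lambda^2\1_{w_j^{n+2}>s}\lesssim4^n\frac{Y_n}s\Big(N^4\Big(\frac{m_n}s\Big)^{2/11}+N^{-2}\Big)\lesssim4^n\frac{Y_n}s\Big(\frac{m_n}s\Big)^{2/33}.
\]
By \eqref{gap}, $w_j^{n+1}>c\kappa2^{-n}N^{-6}$ on the set $\{|v|\le N,\ w_j^{n+2}>0\}$. Hence, with $N=m_n^{-1/99}$,
\[
\int_{U_{n+1}\times\R^3}\lambda^2(w_j^{n+2}\wedge1)\lesssim16^nN^{16}m_n^{2/11}Y_n+N^{-2}Y_n\lesssim16^nm_n^{2/99}Y_n.
\]
The claim follows, because $y\log^2(e+y)\le C(y\wedge1)+C\int_1^\infty\1_{y>s}\log^2(e+s)\,ds$ for $y\ge0$.

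\medskip\noindent{\bf Step 3. Iteration.}
We have $(1+y)\log(1+y)\le Cy\log(e+y)$. So \eqref{shadow}, the Cauchy-Schwarz inequality, \eqref{Z} and $Y_n\le C(H)$ give
\[
M_{n+2}\lesssim4^nm_n^{1/2}Y_n+(Y_nZ)^{1/2}\lesssim4^nm_n^{1/99}Y_n.
\]
By \eqref{virial} at level $n+3$, we get $Y_{n+3}\lesssim M_{n+2}+2^n(M_{n+2}Y_n)^{1/2}$. Thus
\[
Y_{n+3}\le C_*4^nm_n^\theta\,Y_n,\qquad\theta=\tfrac1{198},\qquad1\le C_*\lesssim1.
\]
In particular $Y_3\le C(H)C_*\mathfrak m^\theta$, and $Y_{3k+3}\le C_*64^kY_{3k}^{1+\theta}$ for $k\ge1$. This recursion forces $Y_{3k}\to0$ if $Y_3\le cC_*^{-1/\theta}$, where $c$ is absolute. Since $C_*\le C\kappa^{-C'}$, the condition holds when $\mathfrak m\le c_1\kappa^{1/\alpha}$, for some $c_1=c_1(H,\tau)>0$ and an absolute $\alpha>0$. In that case $|F_\pm-\mu|\le\kappa\omega$ for $\tau\le t\le2\tau$. Take $\kappa=(\mathfrak m/c_1)^\alpha$, which is at most $10^{-2}$ if $\delta_0$ is small.
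\end{proof}

Once the coefficients are bounded, all moments appear, because fast particles leave the domain.

\begin{Lem}\label{LemMom}
Let $\ve\in[0,1]$ and $\tau\in(0,1]$. Let $F$ be a regular solution on $[0,\tau]$ with $|F_\pm-\mu|\le\omega$. Then $F_\pm(\tau)\le C(p,\tau)\jv^{-p}$ for every $p$.
\end{Lem}

\begin{proof}
Now $A$, $\Lambda$ and $E$ are bounded, and $\cL G=A:\na^2G+\vs v\cdot\na G+\Lambda G$. The function $G=\langle x-tv\rangle^{-p}$ is constant along free transport. For $t\le1$ and $x\in\overline\Omega$ it satisfies
\[
|\na G|+|\na^2G|+|v\cdot\na G|\le C_pG,\qquad G\ge c_p\jv^{-p},\qquad G|_{t=0}\ge c_p.
\]
So for large $L=L(p)$, the function $Le^{Lt}G$ is a supersolution that lies above $F_\pm$ at $t=0$ and on $\gin$. The comparison principle concludes the proof.
\end{proof}

\section{Relaxation estimates}\label{Sec5}

We argue by compactness, in the spirit of Desvillettes \cite{Des}. We use the weight
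\[
\zeta=R_2+\frac{x\cdot v}\jv\in[0,2R_2],\qquad\cT_i\zeta\ge\frac{|v|^2-R_2|E|}\jv.
\]
An exponential of such a weight was used by Deng-Duan \cite{DD2} to obtain a spectral gap for soft potentials with inflow.

\begin{Lem}\label{LemRelax}
For all $H,\delta>0$ there is $\sigma>0$ with the following property. Let $F$ be a regular solution on $[0,3]$ with $\ve\le\sigma$, $\cH(F(0))\le H$ and $\cH(F(0))-\cH(F(3))\le\sigma$. Then $\int_1^3\|F-\mu\|_{L^1_{x,v}}dt\le\delta$.
\end{Lem}

\begin{proof}
Suppose not, and take counterexamples $F^n$ with $\sigma=1/n$. By Lemma \ref{LemComp} we may assume $F^n\to F$ in $L^1$. It suffices to show that $F_\pm=\mu$ for $1<t<3$.

\medskip\noindent{\bf Step 1. The limit is a local Maxwellian.}
By \eqref{Hthm} we may assume that, for a.e. $(t,x)$, $\cD^n\to0$, $\vt^n\to1$ and $F^n\to F$ in $L^1_v$. By \eqref{rot}, $F_iF_{i*}$ depends only on $v+v_*$ and $|v-v_*|$. This property is preserved when $F_i$ is convolved with a Gaussian. By the classical description of collision invariants \cite{CIP}, $F_i(t,x,\cdot)$ is therefore zero or a Maxwellian.

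\medskip\noindent{\bf Step 2. Fast particles fix its mean velocity and temperature.}
Let $\Gamma$ be as in \eqref{green} and independent of $s$ for large $s$. By \eqref{flux} and \eqref{locgrad},
\begin{equation}\label{nocoll}
\Big|\int J^n_i\cdot\na\big[\pa_s\Gamma(F^n_i)\big]\Big|\le C(\Gamma,H)\Big(\int\cD^n\Big)^{1/2}\to0.
\end{equation}
Let $L$ bound all the fields $E^n$. Choose $N\ge1+4R_2$ so that $\cT^n_i\zeta\ge|v|/2$ for $|v|\ge N$ and all $n$. Let $\Theta$ be smooth and nondecreasing, zero on $(-\infty,0]$, positive on $(0,\infty)$, and one on $[1,\infty)$. For $M>0$ put
\[
\Gamma=e^{-\zeta}\,\Theta\Big(\Big|\log\frac s\mu\Big|-1-2L\zeta\Big)\,\Theta\Big(\frac{|v|^2-N^2}2-2L\zeta\Big)\,\Theta\Big(M-\frac{|v|^2}2-2L\zeta\Big)\,\Theta\Big(t-\frac\zeta{2R_2}\Big).
\]
This function is admissible in \eqref{nocoll}. On its support $|v|\ge N$, and $\cT_i^n$ applied to each of the four arguments is nonpositive. Hence $\cT^n_i\Gamma\le-\Gamma/2$. Moreover $\Gamma\ge0$, and $\Gamma(F_i^n)$ vanishes at $t=0$ and on $\gin$. So \eqref{green} and \eqref{nocoll} give $\int\Gamma(F_i)=0$. Letting $M\to\infty$, we find
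\[
|\log(F_i/\mu)|\le1+4LR_2\qquad\text{for }t>1,\ |v|^2>N^2+8LR_2.
\]
With Step 1, this shows that $F_i=\rho_i(t,x)\mu$ for $1<t<3$, with $\rho_i$ bounded.

\medskip\noindent{\bf Step 3. The density.}
Take $\Gamma=\varphi\,(\beta(s)-\mu)$, where $\varphi\in C_c^\infty((1,3)\times\R^3\times\R^3)$. Here $\beta$ is smooth, constant near infinity, and equal to the identity on the ranges of $\mu$ and $\rho_i\mu$. The boundary term in \eqref{green} tends to zero by \eqref{Hthm} and \eqref{Hbound}. Extend $\rho_\pm$ by $1$ and $\phi$ by $0$ outside $\Omega$. In the limit,
\[
\pa_t\rho_\pm+v\cdot(\na_x\rho_\pm\pm\rho_\pm\na_x\phi)=0\qquad\text{in }(1,3)\times\R^3\times\R^3.
\]
Since $\phi$ is Lipschitz in $x$, we get $\rho_\pm=e^{\mp\phi}$. Then $-\Delta_x\phi+2\sinh\phi=0$ in $\Omega$, with zero boundary values. So $\phi=0$ and $\rho_\pm=1$.
\end{proof}

\begin{Thm}\label{ThmUnif}
For all $H,\kappa>0$ there are $T_1,\ve_1>0$ with the following property. Let $F$ be a regular solution on $[0,T_*]$ with $0\le\ve\le\ve_1$ and $\cH(F(0))\le H$. Then
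\[
\cH(F(t))\le\kappa\quad\text{and}\quad|F_\pm(t)-\mu|\le\kappa\omega\qquad\text{for }T_1\le t\le T_*.
\]
\end{Thm}

\begin{proof}
Let $\delta>0$ be small and take $\sigma$ from Lemma \ref{LemRelax}. Put $\ve_1=\sigma\wedge1$ and $T_1=3H/\sigma+5$, and assume $T_*\ge T_1$. Since $\cH$ is nonincreasing, it drops by at most $\sigma$ on $[3k,3k+3]$ for some integer $0\le k\le H/\sigma$. Lemma \ref{LemRelax} and Theorem \ref{ThmEps} with $\tau=1$ give $|F_\pm-\mu|\le C\delta^\alpha\omega$ at time $3k+3$.

At that time $\hh(F_\pm)\le C\jv^2\omega$, which is integrable. By dominated convergence, $\cH(F(3k+3))$ is bounded by a quantity that depends only on $H$ and $\delta$ and tends to zero with $\delta$. The same then holds for $\cH(F(t))$ and $\|F(t)-\mu\|_{L^1}$ at all later times. Choose $\delta$ small, and apply Theorem \ref{ThmEps} on $[t-2,t]$ for each $t\ge3k+5$.
\end{proof}

The last lemma of this section gives the rate.

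\begin{Lem}\label{LemExp}
For every $C_0>0$ there is $\sigma_0\in(0,1)$ with the following property. Let $F$ be a regular solution on $[0,1]$ with $\ve=0$. Assume $|F_\pm-\mu|\le10^{-2}\omega$, $F_\pm\le C_0\jv^{-12}$ and $\cH(F(0))\le\sigma_0$. Then $\cH(F(1))\le(1-\sigma_0)\cH(F(0))$.
\end{Lem}

\begin{proof}
Otherwise there are such solutions $F^n$ with $0<\cH(F^n(0))=s_n^2\to0$ and $\cH(F^n(0))-\cH(F^n(1))=o(s_n^2)$. Put $f^n=(F^n-\mu)/s_n$, extended by zero outside $\Omega$. By \eqref{Hbound}, $(F_i-\mu)^2\le2(F_i+\mu)\hh(F_i)$. So $\jv^6f^n$ is bounded in $L^\infty_tL^2_{x,v}$, and $E^n/s_n$ is bounded in $L^\infty$. We drop the index $n$ where convenient.

\medskip\noindent{\bf Step 1. Gradients and tails.}
Let $\cJ=\sum_i\int F_i\,a[S](\xi_i+v)\cdot(\xi_i+v)\,dv$ and $G=S-2\mu$. Since $\Phi(z)z=0$, expanding $\cD$ and integrating by parts gives
\[
\cJ-\cD=\iint(\na G+vG)\cdot\Phi(v-v_*)(\na G+vG)_*\,dvdv_*\le C\int\jv^{12}G^2dv.
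\]
Hence $\int\cJ\,dtdx\le Cs_n^2$. By Lemma \ref{LemEll}, $a[S]\ge c\jv^{-3}I$. So $\na f^n$ is bounded in $L^2((0,1)\times\Omega\times B_M)$ for every $M$.

Next use \eqref{green} with $\Gamma=e^{-\zeta}\hh(s)$, regularized as in Lemma \ref{LemH}. We have
\[
\cT_\pm\Gamma=e^{-\zeta}\big(-\hh(s)\,\cT_\pm\zeta\pm E\cdot v\,(s-\mu)\big),\qquad\cT_\pm\zeta\ge|v|-C.
\]
Since $F_i$ is bounded, $F_i\log^2(F_i/\mu)\le C\jv^2\hh(F_i)$. Also $|\na\zeta|\le C\jv^{-1}$. By \eqref{flux}, the collision term is at most $C\int(\cD+\cJ+\int\hh(F_i)dv)\,dtdx$. We conclude that
\begin{equation}\label{tail}
\int_0^1\!\!\int_{\Omega\times\R^3}|v|\,\hh(F^n_i)\le Cs_n^2.
\end{equation}

\medskip\noindent{\bf Step 2. The limit vanishes.}
In $(0,1)\times\R^3\times\R^3$,
\[
(\pa_t+v\cdot\na_x)f^n_\pm=s_n^{-1}\1_\Omega\big(\na\cdot J^n_\pm\mp E^n\cdot\na F^n_\pm\big)-f^n_\pm\,(v\cdot\nn)_+\,\delta_{\pa\Omega}.
\]
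By \eqref{flux}, $J^n/s_n\to0$ in $L^2$. By \eqref{Hthm}, the last term tends to zero in $L^2_tH^{-3/4}_xL^2(B_M)$. The averaging lemma and Step 1 show that a subsequence of $f^n$ converges in $L^2_{t,x,v}$. Its limit $f$ vanishes for $x\notin\Omega$ and solves
\[
(\pa_t+v\cdot\na_x)f_\pm=\mp\mu\,v\cdot\na_x\tilde\phi.
\]
Here $\tilde\phi$ is the Dirichlet potential of $f$, extended by zero. Dividing \eqref{rot} by $s_n$ shows that $f_\pm/\mu$ is a collision invariant. So $f_\pm=(\mathsf a_\pm+\mathsf b_\pm\cdot v+\mathsf c_\pm|v|^2)\mu$, with coefficients that have compact support in $x$.

Now compare powers of $v$. The cubic terms give $\na_x\mathsf c_\pm=0$, so $\mathsf c_\pm=0$. The quadratic terms show that the symmetric gradient of $\mathsf b_\pm$ vanishes, so $\mathsf b_\pm=0$. The linear terms give $\mathsf a_\pm=\mp\tilde\phi$. Then $-\Delta_x\tilde\phi+2\tilde\phi=0$ in $\Omega$, and $f=0$.

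Finally, use $\hh(s)\le(s-\mu)^2/\mu$ on $B_M$, \eqref{tail} outside $B_M$, and \eqref{Ebound} for the field. We get $\limsup_ns_n^{-2}\int_0^1\cH(F^n)\,dt\le C/M$ for every $M$. This contradicts $\cH(F^n(1))=(1-o(1))s_n^2$.
\end{proof}

\section{Proof of the main results}\label{Sec6}

\begin{proof}[Proof of Theorem \ref{Main}]
For $\ve\in(0,1]$ put $F_{0,i}^\ve=F_{0,i}\wedge(\mu/\ve)$. Then $F_0^\ve\to F_0$ in $L^1$ and $\cH(F_0^\ve)\to\cH(F_0)$. Theorem \ref{ThmApprox} gives a global regular solution $F^\ve$ with this datum. By Lemma \ref{LemComp} and a diagonal argument, $F^\ve\to F$ in $L^1$ on bounded time intervals, along a sequence $\ve\to0$.

\medskip\noindent{\bf Step 1. The limit is a renormalized solution.}
Part (1) of Definition \ref{DefRen} follows from \eqref{Hthm}, Fatou's lemma and the energy bound. For part (2), write \eqref{chain} for $u=F_i^\ve$. By Lemma \ref{LemComp}, all terms converge except the quadratic one, $A^\ve\na\tilde\beta(F_i^\ve)\cdot\na\tilde\beta(F^\ve_i)$.

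We may assume that $F^\ve\to F$ in $L^1_v$ for a.e. $(t,x)$. Fix such a point with $\varrho>0$, and fix $\ve'>0$. For $\ve\le\ve'$ we have $A^\ve\ge\vt^\ve a_{\ve'}[S^\ve]$. The right side converges uniformly in $v$ to the continuous positive definite matrix $a_{\ve'}[S]$. Weak lower semicontinuity gives, for every test function $\varphi\ge0$,
\[
\liminf_{\ve\to0}\int\varphi\,A^\ve\na\tilde\beta(F^\ve_i)\cdot\na\tilde\beta(F^\ve_i)\,dv\ge\int\varphi\,a_{\ve'}[S]\na\tilde\beta(F_i)\cdot\na\tilde\beta(F_i)\,dv.
\]
The left side is finite for a.e. $(t,x)$ by \eqref{locgrad}, so $\tilde\beta(F_i)\in H^1_{loc}(\R^3_v)$. Where $\varrho=0$ there is nothing to prove. Let $\ve'\to0$ and apply Fatou's lemma in $(t,x)$. This proves \eqref{ren}.

\medskip\noindent{\bf Step 2. Bounds for $t\ge T$.}
Let $T_1$ be given by Theorem \ref{ThmUnif} for the entropy bound $H+1$ and $\kappa=10^{-2}$. Put $T=T_1+1$. With Lemma \ref{LemMom}, for small $\ve$,
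\begin{equation}\label{late}
|F^\ve_\pm-\mu|\le10^{-2}\omega,\qquad F^\ve_\pm\le C_p\jv^{-p}\qquad\text{for }t\ge T\text{ and all }p.
\end{equation}
In particular $S^\ve\ge\mu$ on $B_1$, so $A^\ve\ge c\jv^{-3}I$. Formula \eqref{chain} with $\beta(u)=u^2$, tested against powers of $\jv$, bounds $\jv^p\na F^\ve$ in $L^2$ on bounded subintervals of $[T,\infty)$. We can therefore pass to the limit in the equation itself and in the traces. So $F$ satisfies \eqref{late} and is a regular solution with $\ve=0$ on every interval $[T,T_*]$. By \eqref{chain}, it has no defect there.

\medskip\noindent{\bf Step 3. Decay.}
Take $\sigma_0$ from Lemma \ref{LemExp} with $C_0=C_{12}$. By Theorem \ref{ThmUnif} and Fatou's lemma, $\cH(F(t))\le\sigma_0$ after a time that depends only on $H$. Lemma \ref{LemExp} then gives $\cH(F(t))\le Ce^{-\sigma_0t}$. By Theorem \ref{ThmEps} with $\ve=0$ and by \eqref{late}, we have $|F_\pm-\mu|\le Ce^{-\alpha\sigma_0t/2}$ for $t\ge T$. Taking the geometric mean with \eqref{late}, and using \eqref{Ebound}, gives \eqref{decay} with $\delta=\alpha\sigma_0/4$.

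\medskip\noindent{\bf Step 4. The solution is classical.}
We use two known facts about bounded weak solutions of
\[
(\pa_t+v\cdot\na_x)f=\na\cdot(\mathsf A\na f)+\mathsf B\cdot\na f+\mathsf s
\]
in a unit kinetic cylinder, with bounded measurable coefficients and $\mathsf A$ uniformly elliptic. First, $f$ is H\"older continuous in a smaller cylinder, with norm at most $C(\|f\|_{L^\infty}+\|\mathsf s\|_{L^\infty})$. The exponent and $C$ depend only on the bounds for $\mathsf A,\mathsf A^{-1},\mathsf B$ \cite{GIMV}. Second, if $\mathsf A,\na\mathsf A,\mathsf B,\mathsf s$ are H\"older continuous, then so are $\na f$, $\na^2f$ and $(\pa_t+v\cdot\na_x)f$, locally \cite{HS}, \cite[Section 6]{GH}.

By \eqref{late} and the standard bounds on the Landau matrix \cite[Section 2]{GH}, $a[S]X\cdot X$ is comparable to $\jv^{-3}(|X|^2+|v\times X|^2)$. Near a point $(t_0,x_0,v_0)$, change variables as in \cite{CSS}:
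\[
v=v_0+Pv',\qquad x=x_0+(t-t_0)v_0+Px',\qquad P=a[\mu](v_0)^{1/2}.
\]
The new equation is elliptic uniformly in $v_0$. Its lower order coefficients grow at most polynomially in $v_0$. Apply the first fact on cylinders whose radius is a suitable negative power of $\langle v_0\rangle$. For $(t,x)$ in a compact subset of $(T,\infty)\times\Omega$, we find that $F$ is H\"older continuous with a fixed exponent. By \eqref{late}, its H\"older norm on $\{|v-v_0|\le1\}$ decays faster than any power of $|v_0|$.

Hence $a[S]$, $\na a[S]$ and $SF_i$ are locally H\"older continuous. The field $E$ is Lipschitz in $(t,x)$, by the radial Poisson equation and the continuity equation, since charge and current are bounded. The second fact completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Small}]
We use the same $F^\ve$. If $h$ and $\ve$ are small, then $\|F^\ve(t)-\mu\|_{L^1}\le C\cH(F_0^\ve)^{1/2}$ for all $t$. Apply Theorem \ref{ThmEps}, with $\tau/2$ in place of $\tau$, on every time interval of length $\tau$. This gives
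\[
|F_\pm^\ve-\mu|\le C\cH(F^\ve_0)^{\alpha/2}\omega\qquad\text{for }t\ge\tau/2.
\]
For small $h$, Lemma \ref{LemMom} now yields \eqref{late} with $T=\tau$. The rest of the previous proof is unchanged.
\end{proof}

\section{Existence for the regularized system}\label{Sec7}

\begin{Thm}\label{ThmApprox}
Let $\ve\in(0,1]$. Let $F_0\ge0$ be symmetric, with $\jv^pF_0\in L^\infty$ for all $p$. Then there is a solution of \eqref{reg} with datum $F_0$ that is regular on every interval $[0,T_*]$.
\end{Thm}

\begin{proof}
It suffices to construct a regular solution on $[0,1]$, since the construction can be repeated. We first replace the drift $v$ in \eqref{reg} by the bounded field $v/\langle v/k\rangle$, $k\ge1$. All bounds below are uniform in $k$.

Let $m^*=\|F_0\|_{L^1}+\int_{\gin}\mu|v\cdot\nn|$. Let $G\ge0$ be a symmetric pair with $\|G_i(t)\|_{L^1}\le m^*$. Compute $E$, $\vt$, $\vs$ and $S$ from $G$. Then $E$ is bounded by \eqref{Ebound}. Since $\vt\varrho\le1/\ve$ and the kernels are bounded, $\vt a_\ve[S]$, $\vt b_\ve[S]$ and $\vt c_\ve[S]$ are bounded in terms of $\ve$ alone. Also $A\ge\ve I$.

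So the linear problem $\cT_iF_i=\cL F_i$, with datum $F_0$ and inflow $\mu$, has bounded measurable coefficients and is uniformly elliptic in $v$. By \cite[Theorem 1.1]{Zhu}, it has a unique bounded weak solution $F=\Psi(G)$, which decays rapidly in $v$. This solution is symmetric by uniqueness and nonnegative by comparison. Integrating the equation gives $\|F_i(t)\|_{L^1}\le m^*$. Comparison with $Le^{Lt}\jv^{-p}$, and \eqref{chain} with $\beta(u)=u^2$, give
\begin{equation}\label{lin}
F_i\le L_p\jv^{-p},\qquad\|\jv^p\na F_i\|_{L^2}\le L_p,
\end{equation}
where $L_p$ depends only on $p$, $\ve$ and $F_0$.

Let $\mathcal K$ be the closed convex subset of $L^1_{t,x,v}$ formed by the pairs $G$ as above with $G_i\le L_6\omega$. Then $\Psi(\mathcal K)\subset\mathcal K$. By \eqref{lin} and the interior H\"older estimate of \cite{GIMV}, $\Psi(\mathcal K)$ is relatively compact. If $G^n\to G$ in $\mathcal K$, the coefficients converge boundedly and in measure. So every limit point of $\Psi(G^n)$ solves the linear problem for $G$, and $\Psi$ is continuous by uniqueness. Schauder's theorem gives a fixed point.

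Finally let $k\to\infty$. The bounds \eqref{lin} and the same compactness let us pass to the limit in the equation and in the traces. The limit is a regular solution of \eqref{reg}.
\end{proof}

\end{document}
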